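# Howe duality in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Howe duality conjecture for symplectic–orthogonal, unitary and quaternionic dual pairs over local fields of characteristic 2. These fields are excluded from the theorems of Waldspurger, Gan–Takeda and Gan–Sun. We also construct a Weil representation for a pair of two odd orthogonal groups, which is special to characteristic 2, and prove Howe duality for it. Our starting point is an idea of Fintzen and Schwein: use Heisenberg groups with centre {±1}, and normalize the Weil representation by the real or quaternionic structure of the Heisenberg representation.

## 1. Introduction

Let $(G,G')$ be a reductive dual pair over a nonarchimedean local field $F$, with Weil representation $\omega$. For $\pi\in\operatorname{Irr}G$, put $\Theta(\pi)=(\omega\otimes\pi^\vee)_G$. Howe's duality conjecture [Ho] says that a nonzero $\Theta(\pi)$ has a unique irreducible quotient $\theta(\pi)$, and that $\theta(\pi)$ determines $\pi$.

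**Known results.** Mínguez [Mi] proved the conjecture for pairs of type II (general linear groups). For pairs of type I, the main results are as follows.

- Kudla [K1] proved that $\Theta(\pi)$ has finite length and treated cuspidal $\pi$. See [MVW] for $\operatorname{char}F\ne2$.
- Waldspurger [Wa] proved the conjecture in odd residue characteristic.
- Gan and Takeda [GT] proved it for symplectic–orthogonal and unitary pairs when $\operatorname{char}F\neq2$.
- Gan and Sun [GS] proved it for quaternionic pairs when $\operatorname{char}F\ne2$.

Recent work such as [Tr] retains the hypothesis $\operatorname{char}F\ne2$. In characteristic 2, Weil [We] constructed the metaplectic extension of the pseudosymplectic group, and Blasco [Bl] studied the dual pairs in that group. We know of no earlier proof of Howe duality for any of the three families of type I in this characteristic.

**The result.** From now on $\operatorname{char}F=2$, and $F^2$ is the subfield of squares. Let $E/F$ be a separable quadratic field extension. Let $\mathbb H$ be the quaternion division algebra over $F$, and $\mathbb H^0$ its subspace of reduced trace zero. Section 2 attaches pairs of groups to the following data.

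| Case | $D$ | $\Lambda$ | $\Lambda'$ | $G\times G'$ |
|---|---|---|---|---|
| 1 | $F$ | $F$ | $0$ | symplectic × even orthogonal |
| 2 | $E$ | $F$ | $F$ | unitary × unitary |
| 3 | $\mathbb H$ | $\mathbb H^0$ | $F$ | quaternionic, type C × type D |
| 4 | $F$ | $F^2$ | $F^2$ | odd orthogonal × odd orthogonal |

Dimensions and Witt indices are arbitrary. Section 3 constructs in each case a Weil representation $\omega$ of $G\times G'$, unique up to a $\{\pm1\}$-valued character.

**Theorem.** *In all four cases, the following hold for $\pi,\pi_1,\pi_2\in\operatorname{Irr}G$. They also hold with $G$ and $G'$ exchanged.*

1. *$\Theta(\pi)$ has finite length.*
2. *Its maximal semisimple quotient $\theta(\pi)$ is zero or irreducible.*
3. *If $\theta(\pi_1)\cong\theta(\pi_2)\neq0$, then $\pi_1\cong\pi_2$.*
4. *$\theta(\pi^\vee)\cong\theta(\pi)^\vee$.*

The pair in Case 4 appears to be new. Its construction depends on replacing the centre $F$ of the Heisenberg group by $\{\pm1\}$.

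**Method and credits.** Fintzen and Schwein [FS, §3] use the real or quaternionic structure on the Heisenberg representation of a finite Heisenberg $\mathbb F_2$-group to reduce the linearization of Weil representations to a question of signs. Their application, since refined by Takaya [Ta], is the construction of supercuspidal representations. We apply the idea to Heisenberg groups over $F$. It gives $\bar\omega\cong\omega$, which is used in Sections 5, 6 and 8.

Our final induction is that of [Mi, GT, GS]. The proofs in [GT, GS] rest on two inputs that are established there only for $\operatorname{char}F\neq2$.

- The first is the structure theory of degenerate principal series. We replace it by Proposition 5.2.
- The second is the MVW involution in [GT], and the Sun–Zhu conservation relation [SZ] in [GS]. We replace it by Proposition 8.2, which reduces the question to $\bar\omega\cong\omega$.

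No result about the theta correspondence is assumed. In particular, we prove the characteristic 2 versions of Kudla's filtration and Rallis's embedding.

## 2. Groups and standard facts

Representations are smooth and complex. We write $\mathcal S(Z)$ for the locally constant, compactly supported functions on $Z$.

### 2.1. Forms

Fix a row of the table. We allow $\Lambda$ and $\Lambda'$ to be exchanged, so each statement about $G$ has a mirror image for $G'$.

Let $t\mapsto\bar t$ be the standard involution of $D$. Let $\operatorname{tr}:D\to F$ be the identity, the trace or the reduced trace, as appropriate. Write $M_{k,l}$ for the $k\times l$ matrices over $D$, and $x^*$ for the conjugate transpose.

Fix a nontrivial continuous character $\psi:F\to\{\pm1\}$. In Case 4, require $\psi(F^2)=1$. For a square matrix $x$, put $\Psi(x)=\psi(\operatorname{tr}\sum_i x_{ii})$. Then $\Psi(xy)=\Psi(yx)$ and $\Psi(x^*)=\Psi(x)$.

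The subgroups $\Lambda$ and $\Lambda'$ are each other's annihilators under $\Psi(xy)$. In Case 4 this holds because $[F:F^2]=2$. Put
$$\operatorname{Her}_\Lambda(k)=\{b\in M_{k,k}: b^*=b,\ b_{ii}\in\Lambda\}.$$
These groups contain all $x+x^*$ and are preserved by $b\mapsto x^*bx$, also for rectangular $x$. Moreover,
$$\operatorname{Her}_\Lambda(k)\text{ and }\operatorname{Her}_{\Lambda'}(k)\text{ are each other's annihilators in }M_{k,k}.\tag{2.1}$$

A *$\Lambda$-space* is $W=D^n$ with a class $A\in M_{n,n}/\operatorname{Her}_\Lambda(n)$ such that $S=A+A^*$ is invertible. Its isometry group is
$$G=\{g:\ g^*Ag+A\in\operatorname{Her}_\Lambda(n)\}.$$
Elements of $G$ satisfy $g^*Sg=S$. A subspace is *isotropic* if the class of $A$ restricts to zero on it. We use Witt's theorem in this setting: every isometry between subspaces of $W$ extends to an element of $G$ [HO, §6.2].

In Cases 1–3, $G$ is the classical group named in the table. In Case 4, give $W\oplus F$ the quadratic form $q(x)+z^2$, where $q(x)=x^*Ax$. Then $G$ is identified with the group $\mathrm{SO}_{n+1}(F)$ of this form by letting $g$ act as
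$$(x,z)\mapsto\big(gx,\ z+\sqrt{q(gx)+q(x)}\big).$$
Thus $G$ is the group of $F$-points of a connected reductive group, except that it is a full even orthogonal group when $\Lambda=0$.

Similarly, let $V=D^m$ be a $\Lambda'$-space, with matrices $B$ and $T=B+B^*$ and isometry group $G'$.

### 2.2. Parabolic subgroups

For $a$ at most the Witt index, write $W=X_a\oplus W_a\oplus X_a^*$. Here the $X_a$ form an isotropic flag with $\dim X_a=a$, and
$$A=\begin{pmatrix}0&0&1\\0&A_a&0\\0&0&0\end{pmatrix}.$$
The stabilizer of $X_a$ is $P_a=(\mathrm{GL}_a\times G_a)U_a$. Here $G_a$ is the isometry group of $W_a$, and $\mathrm{GL}_a=\mathrm{GL}_a(D)$ is embedded by $\mathbf m(g)=\operatorname{diag}(g,1,g^{*-1})$.

The group $U_a$ is an extension of $M_{a,n-2a}$ by $\{\mathbf n(b):b\in\operatorname{Her}_\Lambda(a)\}$, where $\mathbf n(b)$ has $b$ in its upper right corner. Let $w_a\in G$ exchange the bases of $X_a$ and $X_a^*$ and fix $W_a$. For $V$ we use the notation $Y_a,V_a,P'_a,G'_a$.

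Let $\nu(g)$ be the module of $g\in \mathrm{GL}_a$ acting on $D^a$. Put
$$\kappa=\frac{\dim_{F^2}\Lambda}{\dim_{F^2}D},\qquad d=n-1+2\kappa,\qquad d'=m+1-2\kappa,\qquad s=\frac{m-d}2=\frac{d'-n}2 .$$
The action of scalars on $U_a$ shows that the modulus character of $P_a$ is $\nu^{d-a}$. That of $P'_a$ is $\nu^{d'-a}$. Exchanging $W$ and $V$ changes $s$ to $-s$.

Write $\times$ and $\rtimes$ for normalized parabolic induction, and $R_a$ for the normalized Jacquet functor of $P_a$ or $P'_a$. Put $\tau^w(g)=\tau(g^{*-1})$. A character of $D^\times$ is viewed as a character of each $\mathrm{GL}_a$ through the Dieudonné determinant.

For $\tau\in\operatorname{Irr}\mathrm{GL}_a$, let $e(\tau)$ be the real number such that $\tau\nu^{-e(\tau)}$ has unitary central character. A representation of $G$ is *cuspidal* if it is killed by all $R_a$ with $a\ge1$. A *factor* of a representation means a composition factor.

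We use the following facts, which hold in every characteristic. See [BZ2, Re] for (F1)–(F4), and [BHLS, LM] for (F5).

**(F1)** Induction and $R_a$ are exact, transitive, and preserve finite length. We have
$$\operatorname{Hom}(\pi,\tau\rtimes\sigma)=\operatorname{Hom}(R_a\pi,\tau\otimes\sigma),\qquad \operatorname{Hom}(\tau\rtimes\sigma,\pi)=\operatorname{Hom}(\tau^w\otimes\sigma,R_a\pi),$$
and $R_a(\pi^\vee)\cong(R_a\pi)^{w\vee}$.

**(F2)** (Geometric lemma.) Let $\tau\in\operatorname{Irr}\mathrm{GL}_a$ and $\sigma\in\operatorname{Irr}G_a$. Up to semisimplification,
$$R_a(\tau\rtimes\sigma)=\sum(\tau_1\times\tau_4\times\tau_3^w)\otimes(\tau_2\rtimes\sigma_0).$$
The sum is over $a=a_1+a_2+a_3$, factors $\tau_1\otimes\tau_2\otimes\tau_3$ of the corresponding Jacquet module of $\tau$, and factors $\tau_4\otimes\sigma_0$ of $R_{a_2}\sigma$.

**(F3)** (Casselman's criterion.) Let $\pi\in\operatorname{Irr}G$. If $e(\tau)\ge0$ for every factor $\tau\otimes\sigma$ of every $R_a\pi$ with $a\ge1$, then $\pi$ is tempered, hence unitary. Likewise, $\tau\nu^{-e(\tau)}$ is tempered if $e(\tau_1)\ge e(\tau)$ for every factor $\tau_1\otimes\tau_2$ of its Jacquet modules.

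**(F4)** The Bernstein centre of $\mathrm{GL}_a$ separates cuspidal supports and contains the projector onto the cuspidal part. In particular, a finite length representation of $\mathrm{GL}_a\times G_a$ is a direct sum indexed by cuspidal supports for $\mathrm{GL}_a$. The cuspidal part of a representation of $G$ is a semisimple direct summand, and it vanishes for representations induced from $P_a$ with $a\geq1$. An irreducible cuspidal $\pi$ is unitary, and its isotypic part in $\mathcal S(G)$ is $\pi\otimes\pi^\vee$.

**(F5)** For irreducible cuspidal $\tau_1,\tau_2$, the product $\tau_1\times\tau_2$ is irreducible unless $\tau_2\cong\tau_1\nu^x$ for some real $x\neq0$. An irreducible product does not depend on the order of its terms. For a character $\eta$ of $D^\times$, the $a$-fold product $\eta^{\times a}$ is irreducible. Irreducible tempered representations are products of discrete series. For unitary $\chi$, the discrete series with cuspidal support in $\{\chi\nu^x:x\in\mathbb R\}$ are the twisted Steinberg representations $\chi\mathrm{St}_k$.

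For a full even orthogonal group, (F2) is again an instance of [BZ2, Theorem 5.2]. The other facts follow by restriction to the identity component. The split group $\mathrm O_2$ has no nonzero cuspidal representations in our sense.

## 3. The Weil representation

### 3.1. The Heisenberg group

Regard $M_{m,n}$ as $V\otimes W$ through $v\otimes w=vw^*$. Define $\mathcal H=\mathcal H(W,V)=\{\pm1\}\times M_{m,n}$ by
$$(z,x)(z',y)=(zz'\,\Psi(x^*ByS),\ x+y).$$
Its commutator pairing $\Psi(x^*TyS)$ is nondegenerate. Put $c(x)=\Psi(x^*BxA)$. For $g\in G$ and $h\in G'$, define
$$g(z,x)=(z,xg^*),\qquad h(z,x)=(z\,c(x)c(hx),\ hx).$$

Clearly $G$ acts by automorphisms. We also have
$$c(x+y)c(x)c(y)\,\Psi(x^*ByS)=\Psi(xAy^*T).$$
Hence $(z,x)\mapsto(zc(x),x^*)$ is an isomorphism $\mathcal H(W,V)\to\mathcal H(V,W)$. It exchanges the two formulas for the actions. So $G'$ also acts by automorphisms, and the construction is symmetric in $W$ and $V$.

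The two actions commute, because (2.1) gives
$$c(x)c(hx)c(xg^*)c(hxg^*)=\Psi\big(x^*(h^*Bh+B)x\,(g^*Ag+A)\big)=1.$$
For the same reason, changing $A$ within its class changes neither the group nor the actions. By symmetry, changing $B$ within its class gives isomorphic data. Orthogonal sums of spaces give central products of Heisenberg groups.

For isotropic $X\subset W$, call the subgroup $\{1\}\times(V\otimes X)$ the *lift* of $V\otimes X$. Symmetrically, for isotropic $Y\subset V$, the lift of $Y\otimes W$ is $\{(c(x),x):x\in Y\otimes W\}$. By (2.1), $c$ is $G$-invariant on $Y\otimes W$.

By the Stone–von Neumann theorem, $\mathcal H$ has a unique irreducible representation $\rho$ with nontrivial central character, and $\rho$ is unitary. Since that character is real, $\bar\rho\cong\rho$. So some antiunitary operator $J$ commutes with $\rho$. It is unique up to a scalar, and $J^2=\pm1$. This is the analogue of the real or quaternionic structure in [FS].

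An operator $r$ *implements* an automorphism $\alpha$ of $\mathcal H$ if $r\rho(v)r^{-1}=\rho(\alpha v)$ for all $v\in\mathcal H$. By Schur's lemma, each element of $G\times G'$ is implemented by a unitary operator commuting with $J$, and this operator is unique up to sign.

**Definition.** A *Weil representation* is a smooth representation $\omega$ of $G\times G'$ by such operators.

Thus $\bar\omega\cong\omega$. The bilinear form $(\phi_1,\phi_2)=\langle\phi_1,J\phi_2\rangle$ is invariant under $\mathcal H$ and under $G\times G'$. Any other smooth linearization is a twist of $\omega$ by a character, which does not affect parts 1–3 of the Theorem.

### 3.2. The mixed model

Write $x=(x_1,x_0,x_2)$ according to $W=X_a\oplus W_a\oplus X_a^*$. Let $\rho_a$ be the Heisenberg representation of $\mathcal H(W_a,V)$, extended trivially to the lift of $V\otimes X_a$. Inducing it to $\mathcal H$ gives $\rho$.

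Restricting functions to the elements $(1,(0,0,y))$ realizes $\rho$ on $\mathcal S(M_{m,a})\otimes\rho_a$. The element $(1,(x_1,0,0))$ multiplies by $\Psi(x_1^*Ty)$, and $(1,(0,0,x_2))$ translates by $x_2$. Therefore
$$\phi\mapsto\phi(0)\ \text{ identifies the coinvariants of the lift of }V\otimes X_a\text{ with }\rho_a.\tag{3.1}$$

For $u\in U_a$, write $(0,0,y)u^{*-1}=(yb,y\xi,y)$. Every $\xi\in M_{a,n-2a}$ arises in this way. Transport of structure gives a representation $r$ of $\mathrm{GL}_aU_a$ by implementing operators:
$$r(\mathbf m(g))\phi(y)=\nu(g)^{m/2}\phi(yg),\qquad r(u)\phi(y)=\rho_a\big(\Psi(b^*y^*By),\,y\xi\big)\phi(y).\tag{3.2}$$
In particular, $r(\mathbf n(b))$ is multiplication by
$$f_b(y)=\Psi(b\,y^*By).$$

The element $w_a$ exchanges multiplications and translations. So it is implemented by the unitary Fourier transform $\mathcal F$ with kernel $\Psi(y^*Ty')$. Finally, $(g_0,h)\in G_a\times G'$ is implemented by $\phi\mapsto r_a\,\phi(h^{-1}y)$, where $r_a$ implements it on $\rho_a$.

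We regard $y\in M_{m,a}$ as a map $X_a\to V$ and put
$$\mu(y)=y^*By\ \in\ M_{a,a}/\operatorname{Her}_{\Lambda'}(a).$$
By (2.1), the target of $\mu$ is the dual group of $\operatorname{Her}_\Lambda(a)$.

### 3.3. Existence

For invertible $b\in\operatorname{Her}_\Lambda(k)$, the integral of $f_b$ over any large lattice in $M_{m,k}$ equals $\gamma(b)\nu(b)^{-m/2}$. Here $\gamma(b)$ is Weil's index, of absolute value 1 [We, nos. 14, 27]. Since $f_b$ is real, $\gamma(b)=\pm1$.

We use one further fact about the index [We, no. 28], [JL, §1]. Let $K/F$ be a separable quadratic algebra, with norm $N$ and associated quadratic character $\epsilon_K$. Then the index of $\psi(tN)$ is $\epsilon_K(t)$ times the index of $\psi(N)$.

**Lemma 3.1.** *Suppose $\Lambda\ne0$. There are a sign $\varepsilon$ and a character $\chi:D^\times\to\{\pm1\}$ with $\chi(\bar t)=\chi(t)$ such that $\gamma(b)=\varepsilon^k\chi(b)$ for all $k$ and all invertible $b\in\operatorname{Her}_\Lambda(k)$.*

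*Proof.* Both sides are multiplicative in orthogonal sums and invariant under $b\mapsto gbg^*$. We have $1\in\Lambda$, and the form $b\oplus1$ is diagonalizable. So we may assume $k=1$.

*Suppose $\Lambda=F^2$.* Then $\gamma(t^2)=\gamma(1)$, and we take $\chi=1$.

*Suppose $\Lambda=F$.* Then $f_b=\psi(bq)$, where $q(y)=\operatorname{tr}(y^*By)$ is a nondegenerate quadratic form over $F$. This form is an orthogonal sum of multiples of binary norm forms. Hence $\gamma(b)=\gamma(1)\chi_0(b)$ for a character $\chi_0:F^\times\to\{\pm1\}$. By invariance, $\chi_0(t\bar t)=1$ for $t\in D^\times$.

If $D=F$, take $\chi=\chi_0$. If $D=\mathbb H$, the reduced norm is surjective, so $\chi_0=1$ and we take $\chi=1$. If $D=E$, separability makes $F^\times/F^{\times2}\to E^\times/E^{\times2}$ an injection of compact groups of exponent 2. So $\chi_0$ extends to $\chi:E^\times\to\{\pm1\}$, and $\chi(t\bar t)=1$.

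*Suppose $\Lambda=\mathbb H^0$.* Diagonalizing $V$, we may assume $m=1$. Then $B\in\mathbb H$ and $\operatorname{tr}B\ne0$, so $K=F(B)$ is a separable quadratic field. Write $\mathbb H=K\oplus Kj$, with $jt=\bar tj$ for $t\in K$ and $j^2\in F^\times$. Let $p:\mathbb H\to K$ be the projection.

We have $b=b_0+b_1j$ with $b_0\in F$, and
$$f_b(y)=\psi\big(\operatorname{tr}(B)\,p(yb\bar y)\big).$$
The $K$-Hermitian form $p(yb\bar y')$ on $\mathbb H$ has determinant $j^2(b_0^2+N(b_1)j^2)=j^2\operatorname{Nrd}(b)$ in the basis $1,j$. Diagonalizing it gives $\gamma(b)=\epsilon_K(j^2)\,\epsilon_K(\operatorname{Nrd}b)$. ∎

**Proposition 3.2.** *A Weil representation exists.*

This is the analogue of Kudla's splitting [K2]. For the metaplectic extension over dual pairs in characteristic 2, see also [Bl].

*Proof.* We first linearize $G$ alone when $W=X_k\oplus X_k^*$.

If $\Lambda=0$, then $V$ is symplectic, hence hyperbolic. In the mirror image of the mixed model, for a maximal isotropic subspace of $V$, the group $G$ acts by substitution. This action is smooth, unitary and real.

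Suppose $\Lambda\ne0$, and put $P=P_k$ and $w=w_k$. The open cell $\Omega=PwP$ is dense. Indeed $G=\bigcup_iPw_iP$, and on each hyperbolic plane the identity is a limit of matrices $\left(\begin{smallmatrix}1&0\\ \lambda&1\end{smallmatrix}\right)$ with $0\ne\lambda\in\Lambda$.

With $\varepsilon,\chi$ from Lemma 3.1, define
$$\omega|_P=\chi\otimes r,\qquad \omega(pwp')=\varepsilon^k\omega(p)\mathcal F\omega(p').$$
This is well defined because $\mathcal F\omega(\mathbf m(g))=\omega(\mathbf m(g^{*-1}))\mathcal F$.

We claim that $\omega(gg')=\omega(g)\omega(g')$ whenever $g,g',gg'\in\Omega$. By $P$-equivariance on both sides, it suffices to check the relation
$$w\,\mathbf n(b)\,w=\mathbf n(b^{-1})\,\mathbf m(b^{-1})\,w\,\mathbf n(b^{-1})$$
for invertible $b$. Completing the square gives $\mathcal Ff_b=\gamma(b)\nu(b)^{-m/2}f_{b^{-1}}$. Therefore
$$\mathcal F\,r(\mathbf n(b))\,\mathcal F=\gamma(b)\,r(\mathbf n(b^{-1}))\,r(\mathbf m(b^{-1}))\,\mathcal F\,r(\mathbf n(b^{-1})).$$
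Lemma 3.1 now proves the claim.

A map with this multiplicative property on a dense open subset extends to a homomorphism on the whole group [We, no. 42]. The resulting operators are real and unitary. Every vector is fixed by open subgroups of $P$ and of $wU_kw$, so the representation is smooth.

For general $W$, the space $W^\square=W\oplus W$ is hyperbolic, since the diagonal $\Delta W$ is isotropic. Let $G^\square$ be its isometry group. Its Heisenberg representation is $\rho\otimes\rho$. The linearization just constructed has the form $\omega(g)\otimes1$ on $G\times1\subset G^\square$. This linearizes $G$. By symmetry we can also linearize $G'$.

It remains to show that the two linearizations commute. Realize $\rho\otimes\rho$ on $\mathcal S(M_{m,n})$ using $\Delta W$. For $h\in G'$, the operator $\omega(h)\otimes\omega(h)$ is a multiple of $\phi\mapsto\phi(h^{-1}y)$. This substitution commutes with the operators (3.2) and with the Fourier transforms in any set of columns. Those operators implement generators of $G^\square$. Hence $\omega(h)\otimes\omega(h)$ commutes with $\omega(g)\otimes1$. ∎

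### 3.4. Smaller Weil representations

Fix a Weil representation $\omega$. On $\mathrm{GL}_aU_a$ it differs from $r$ by a character. This character is trivial on $U_a$, which lies in the commutator subgroup. It takes values $\pm1$, because $\omega$ and $r$ both commute with $J$. Thus $U_a$ acts by (3.2), and
$$\omega(\mathbf m(g)g_0,h)\phi(y)=\chi(g)\,\nu(g)^{m/2}\,\omega_{a,0}(g_0,h)\,\phi(h^{-1}yg).\tag{3.3}$$
Here $\chi:D^\times\to\{\pm1\}$ is a character, and $\omega_{a,0}$ is a Weil representation for $(W_a,V)$.

Restriction to the diagonal torus shows that $\chi$ is independent of $a$, and that $\omega_{a,0}$ has the same character $\chi$. Conjugation by $w_a$ shows that $\chi^w=\chi$. If $W$ is anisotropic, any $\chi$ with $\chi^2=1$ and $\chi^w=\chi$ will do. The mirror construction gives a character $\chi'$ and representations $\omega_{0,b}$.

Passing from $\omega$ to $\omega_{a,0}$ does not change $\chi'$. Indeed, by (3.1), $\chi'$ is the sign with which $\mathrm{GL}(Y_b)$ acts on the coinvariants of the lift of $Y_b\otimes W$. On the tensor factor $\mathcal S(M_{m,a})$, these coinvariants are given by integration over $\operatorname{Hom}(X_a,Y_b)$, which contributes only a positive character.

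Reducing both spaces gives a Weil representation $\omega_{a,b}$ for $(W_a,V_b)$, with the same characters $\chi,\chi'$. The order of the two reductions does not matter. To see this, split $V\otimes W$ into four blocks using $W=(X_a\oplus X_a^*)\oplus W_a$ and the analogous decomposition of $V$. In either order, $G_a\times G'_b$ acts trivially on the tensor factor of $\rho$ for the hyperbolic–hyperbolic block, by substitution on those for the two mixed blocks, and by $\omega_{a,b}$ on the last.

## 4. Jacquet modules of the Weil representation

For a representation $\tau$ of $\mathrm{GL}_a$, put $\tilde\tau=\tau\chi\chi'$. Put
$$\eta_0=\chi\nu^{s+1/2}.$$
The next result is Kudla's filtration [K1] in our setting.

**Proposition 4.1.** *The representation $R_a\omega$ of $\mathrm{GL}_a\times G_a\times G'$ has a filtration with quotients $Q^0,\dots,Q^a$, of which $Q^a$ is a subrepresentation. The quotient $Q^k$ is zero if $k$ exceeds the Witt index of $V$. Otherwise:*

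1. *$Q^0=\chi\nu^{s+a/2}\otimes\omega_{a,0}$.*
2. *For $k<a$, the restriction of $Q^k$ to $\mathrm{GL}_a$ is $\chi\nu^{s+(a-k)/2}\times\Sigma$, for some representation $\Sigma$ of $\mathrm{GL}_k$.*
3. *For $k>0$, the restriction of $Q^k$ to $G'$ is parabolically induced from $P'_k$.*
4. *For $\tau\in\operatorname{Irr}\mathrm{GL}_a$, the maximal $\tau$-isotypic quotient of $Q^a$ is $\tau\otimes(\tilde\tau^\vee\rtimes\omega_{a,a})$. The induction is from $P'_a$ to $G'$.*

*Proof.* By (2.1) and (3.2), taking coinvariants under the elements $\mathbf n(b)$ amounts to restricting functions to $\mu^{-1}(0)$. This is the set of maps $y:X_a\to V$ with isotropic image. Filter by the rank $k$ of $y$. The stratum of rank $a$ is open, and by Witt's theorem each nonempty stratum is one orbit of $\mathrm{GL}_a\times G'$.

The group $U_a$ acts fibrewise. Take $y$ with kernel $X_{a-k}$ and image $Y_k$. The $G$-invariance of $c$ on $Y_k\otimes W$ gives
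$$1=c(0,0,y)=c(yb,y\xi,y)=c(0,y\xi,0)\,\Psi(b^*y^*By).$$
So the elements in (3.2) run through the lift of $Y_k\otimes W_a$.

Apply the mirror images of (3.1)–(3.3) to $\omega_{a,0}$. They show that the $U_a$-coinvariants of the fibre at $y$ are $\omega_{a,k}$. On this space $\mathrm{GL}(Y_k)$ acts by $\chi'\nu^{(n-2a)/2}$, and the unipotent radical of $P'_k$ acts trivially.

The quotient $Q^k$ is compactly induced from this fibre. The stabilizer of $y$ is $\{(g,h):hy=yg\}$. It lies in $L\times P'_k$, where $L\subset\mathrm{GL}_a$ is the stabilizer of $X_{a-k}$. It contains $\mathrm{GL}(X_{a-k})$ and the unipotent radicals of $L$ and $P'_k$, and both radicals act trivially on the fibre.

Now induce in stages through $L\times P'_k$. After normalization, the exponent on $\mathrm{GL}(X_{a-k})$ is
$$\frac m2-\frac{d-a}2-\frac k2=s+\frac{a-k}2.$$
This proves 1–3.

For $k=a$, the normalized exponent on $\mathrm{GL}(X_a)$ is $s+a/2$. On $\mathrm{GL}(Y_a)$ it is $(n-2a)/2-(d'-a)/2=-s-a/2$. Multiplying functions by a power of $\nu$ removes both exponents. Hence
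$$Q^a=\operatorname{Ind}_{P'_a}^{G'}\big(\mathcal S(\mathrm{GL}_a)\otimes\omega_{a,a}\big),$$
where $(g,g')$ acts on $\mathcal S(\mathrm{GL}_a)$ by $f\mapsto\chi(g)\chi'(g')f(g'^{-1}yg)$. This gives 4. ∎

**Corollary 4.2.** *Let $\pi,\tau,\sigma,\pi'$ be irreducible, with $\pi\hookrightarrow\tau\rtimes\sigma$. Suppose the cuspidal support of $\tau$ does not contain $\eta_0$. Then there is an injection*
$$\operatorname{Hom}_{G\times G'}(\omega,\pi\otimes\pi')\hookrightarrow\operatorname{Hom}_{\mathrm{GL}_a\times G_a\times G'_a}\big(\tilde\tau^{\vee w}\otimes\omega_{a,a},\ \sigma\otimes R_a\pi'\big).$$
*The right side is read as zero if $a$ exceeds the Witt index of $V$.*

*Proof.* The left side embeds in $\operatorname{Hom}(R_a\omega,\tau\otimes\sigma\otimes\pi')$. For $j\geq1$, the character $\chi\nu^{s+j/2}$ of $\mathrm{GL}_j$ has $\eta_0$ in its cuspidal support. So $\tau$ is not a quotient of $Q^k$ for $k<a$, and restriction to $Q^a$ is injective. Apply Proposition 4.1(4) and (F1). ∎

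## 5. Doubling

Realize $\omega\otimes\omega$ on $\mathcal S=\mathcal S(M_{m,n})$ using $\Delta W\subset W^\square$. The lift of $V\otimes\Delta W$ is the image of the diagonal copy of $\mathcal H$. By (3.1), evaluation at $0$ is therefore a multiple of the invariant bilinear form. It follows that the diagonal $G'$ acts on $\mathcal S$ exactly by $\phi\mapsto\phi(h^{-1}y)$.

Let $\omega^\square$ be the linearization of $G^\square$ on $\mathcal S$ from Proposition 3.2. It commutes with $G'$. Its restriction to $G\times G$ differs from $\omega\otimes\omega$ by a character. Put
$$\mathcal R=\mathcal S_{G'}=(\omega\otimes\omega)_{G'}.$$

The next lemma is Rallis's theorem [Ra], [MVW, Ch. 3] in our setting.

**Lemma 5.1.** *If $(\omega^\square(g)\phi)(0)=0$ for all $g\in G^\square$, then $\phi$ has image zero in $\mathcal R$.*

*Proof.* We use the localization principle [BZ1, §2]. Given a continuous $G'$-invariant map of locally profinite spaces $Z\to Z_1$, a function in $\mathcal S(Z)$ vanishes in the $G'$-coinvariants if its restriction to each fibre does.

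The hypothesis depends only on the class of $\phi$ in $\mathcal R$, and it gives $\phi(0)=0$. Suppose $k\geq1$ and $\phi$ vanishes on matrices of rank less than $k$. Its restriction to the locus $Z_k$ of rank $k$ then has compact support.

We show that this restriction vanishes in $\mathcal S(Z_k)_{G'}$. We can then change $\phi$ within its class so that it vanishes in rank at most $k$, and induction finishes the proof.

Apply localization to $y\mapsto\ker y$, and move the kernel using $\mathrm{GL}_n$. It suffices to treat $\phi_0(y)=\phi(y,0)$, a compactly supported function on the set $Z$ of injective $y\in M_{m,k}$. Applying the hypothesis to $w_k\mathbf n(b\oplus0)$ gives
$$\int_Z\Psi(b\,\mu(y))\,\phi_0(y)\,dy=0\qquad\text{for all }b\in\operatorname{Her}_\Lambda(k).$$
By (2.1) and Fourier inversion, $\mu_*(\phi_0\,dy)=0$.

The map $\mu$ is polynomial over the local field $F^2$. Its derivative at $y$ is
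$$y'\mapsto y^*By'+y'^*By\equiv y^*Ty'\pmod{\operatorname{Her}_{\Lambda'}(k)}.$$
This is surjective when $y$ is injective, so $\mu|_Z$ is a submersion. Thus $\mu_*(\phi_0\,dy)$ has a locally constant density. Its values are the integrals of $\phi_0$ over the fibres, for positive $G'$-invariant measures. All these integrals vanish.

By Witt's theorem, each nonempty fibre is a single $G'$-orbit. Its space of coinvariants is therefore detected by the invariant integral. A second application of localization finishes the proof. ∎

Let $P\subset G^\square$ be the stabilizer of $\Delta W$. Its modulus character is $\nu^d$. By (3.3), $(\omega^\square(p)\phi)(0)=\zeta(p)\phi(0)$ for $p\in P$, where $\zeta$ is $\nu^{m/2}$ times a $\{\pm1\}$-valued character. For real $z$, let $I_z$ be the *unnormalized* induction of $\zeta\nu^z$ from $P$ to $G^\square$. Then
$$\mathcal R\hookrightarrow I_0,\qquad I_0^\vee\cong I_{-2s}.\tag{5.1}$$
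The embedding comes from Lemma 5.1. In particular, $\mathcal R$ is admissible for $G^\square$.

**Proposition 5.2.** *If $s\le0$, there is a $G^\square$-equivariant surjection $I_{-2s}\to\mathcal R$.*

*Proof.* By (5.1), it suffices to find a nondegenerate invariant bilinear form on $\mathcal R$. As in Li's work [Li], consider
$$\beta(\phi_1,\phi_2)=\int_{G'}\int_{M_{m,n}}\phi_1(h^{-1}y)\,\phi_2(y)\,dy\,dh .$$

*Convergence.* By the Cartan decomposition, $G'$ is a union of sets $CtC$ for a fixed compact set $C$. Here $t=\mathbf m(\operatorname{diag}(t_1,\dots,t_l))$, the integer $l$ is the Witt index of $V$, and the $t_i$ are powers of a uniformizer of $D$ with $\nu(t_1)\ge\dots\ge\nu(t_l)\ge1$.

The volume of $CtC$ is $O(\prod_i\nu(t_i)^{d'+1-2i})$. Bounding $\phi_1,\phi_2$ by multiples of the characteristic function of a lattice shows that the inner integral is $O(\prod_i\nu(t_i)^{-n})$ on $CtC$. Since
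$$d'+1-2i-n=2s+1-2i<0,$$
the double integral converges absolutely.

The form $\beta$ is symmetric and factors through $\mathcal R$. It is $G^\square$-invariant because $\omega^\square$ is real and unitary.

*Nondegeneracy.* Put $O_\phi(y)=\int_{G'}\phi(h^{-1}y)\,dh$. By the convergence just proved, this is locally integrable for $\phi\in\mathcal S$. If $\phi$ lies in the radical of $\beta$, then $O_\phi=0$ almost everywhere.

Let $f$ be the characteristic function of a lattice containing the support of $\phi$. The function $O_f$ is $G'$-invariant, finite almost everywhere, and positive on that lattice. Put $f_1=f/O_f$ on the lattice, and $f_1=0$ elsewhere. Then $O_{f_1}=1$ almost everywhere on the lattice. Fubini's theorem gives
$$\int\phi=\int\phi\,O_{f_1}=\int O_\phi\,f_1=0.$$

The radical is stable under $G^\square$, and hence under $\mathcal F$. So every $\phi$ in it satisfies $\phi(0)=\int\mathcal F\phi=0$. Applying this to all $\omega^\square(g)\phi$ and using Lemma 5.1, we find that $\phi$ vanishes in $\mathcal R$. ∎

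We now restrict to $G\times G$. We twist $\mathcal R$ and all the $I_z$ by the character that turns $\omega^\square|_{G\times G}$ into $\omega\otimes\omega$. The following filtration is the usual one of Kudla and Rallis; compare [GT, §3].

**Lemma 5.3.** *The representation $I_z$ has a finite $G\times G$-filtration whose bottom term is the regular representation $\mathcal S(G)$. Each other quotient, restricted to the first copy of $G$, has the form $\chi\nu^{s+z+t/2}\rtimes\Sigma$, induced from $P_t$ for some $t\ge1$.*

*Proof.* The space $I_z$ consists of the sections of an equivariant line bundle on the set of $n$-dimensional isotropic subspaces $L\subset W^\square$. The fibre at $L$ is the line of coinvariants of $\omega\otimes\omega$ under the lift of $V\otimes L$, twisted by the $z$-th power of the module on $L$.

Such an $L$ meets the two copies of $W$ in isotropic subspaces $X,X'$ of a common dimension $t$. It corresponds to an isometry $X^\perp/X\to X'^\perp/X'$. By Witt's theorem, $t$ determines the $G\times G$-orbit of $L$. Filter by the open conditions $t\le t_0$.

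A representative of the orbit is $L_t=(X_t\oplus X_t)+\Delta W_t$. In the mixed model for $X_t$, the map onto the coinvariant line at $L_t$ is
$$\phi_1\otimes\phi_2\mapsto(\phi_1(0),\phi_2(0)).$$
For $t=0$, the stabilizer is the diagonal $G$, which acts trivially on the fibre. This gives $\mathcal S(G)$.

For $t\ge1$, the stabilizer lies in $P_t\times G$ and contains its normal subgroup $\mathrm{GL}_tU_t\times1$. By (3.2) and (3.3), that subgroup acts on the fibre by $\chi\nu^{m/2+z}$. Induce in stages and normalize by $\nu^{-(d-t)/2}$. ∎

## 6. Finite length

We prove part 1 of the Theorem by induction on $m+n$, following Kudla's method.

Suppose first that $\pi\hookrightarrow\tau\rtimes\sigma$, where $\tau\in\operatorname{Irr}\mathrm{GL}_a$ is cuspidal, $a\ge1$, and $\sigma$ is irreducible. By Frobenius reciprocity, $\Theta(\pi)$ is a quotient of
$$(R_a\omega\otimes\tau^\vee\otimes\sigma^\vee)_{\mathrm{GL}_a\times G_a}.$$
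Write $\Theta_{a,b}$ for the lift defined by $\omega_{a,b}$. The term $Q^a$ contributes a quotient of $\tilde\tau^\vee\rtimes\Theta_{a,a}(\sigma)$. If $a>1$, the other terms contribute nothing, since $\tau$ is cuspidal. If $a=1$, the term $Q^0$ contributes zero or $\Theta_{1,0}(\sigma)$. All these have finite length by induction.

Now let $\pi$ be cuspidal. Write $\Theta(\pi)=\Theta_c\oplus\Theta_{nc}$, where $\Theta_c$ is the cuspidal part. By the mirror image of Proposition 4.1, $R_b\Theta(\pi)$ is a character tensored with $\Theta_{0,b}(\pi)$ for each $b\ge1$. It has finite length by induction. Every nonzero subquotient of $\Theta_{nc}$ has some nonzero $R_b$ with $b\geq1$, so $\Theta_{nc}$ has finite length.

The representation $\pi\otimes\Theta_c$ is a direct summand of $\omega$. Since $\bar\omega\cong\omega$ and $\bar\pi\cong\pi^\vee$, so is $\pi^\vee\otimes\bar\Theta_c$. Hence $\Theta_c\otimes\bar\Theta_c$ is a direct summand of $(\omega\otimes\omega)_G$. By the mirror images of (5.1) and Lemma 5.3, it embeds in $\mathcal S(G')$.

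If $\Theta_c$ contained a direct sum $\pi'_1\oplus\pi'_2$ of irreducible representations, then $(\pi'_1\oplus\pi'_2)\otimes(\pi'_1)^\vee$ would embed in $\mathcal S(G')$. This contradicts (F4). So $\Theta_c$ has length at most one. ∎

## 7. Three lemmas on irreducible representations

This section does not involve $\omega$. It uses only $\chi^2=1$ and $\chi^w=\chi$. Let $\mathcal C_\chi$ be the set of characters $\chi\nu^x$ of $D^\times$ with $x\in\mathbb R$.

Call an irreducible $\tau\otimes\sigma$ *isolated* if it is the only factor of $R_a(\tau\rtimes\sigma)$, counted with multiplicity, whose first component has the cuspidal support of $\tau$.

**Lemma 7.1.** *If $\tau\otimes\sigma$ is isolated, then $\tau\rtimes\sigma$ has a unique irreducible subrepresentation $\pi$. The summand of $R_a\pi$ with the cuspidal support of $\tau$ is $\tau\otimes\sigma$, and $\pi^\vee\hookrightarrow\tau^{w\vee}\rtimes\sigma^\vee$.*

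*Proof.* For each irreducible subrepresentation $\pi$, Frobenius reciprocity makes $\tau\otimes\sigma$ a quotient of $R_a\pi$. Exactness of $R_a$ and (F4) give the first two claims. By (F1), $\tau^{w\vee}\otimes\sigma^\vee$ is then a direct summand of $R_a(\pi^\vee)$. This gives the last claim. ∎

Let $\eta=\chi\nu^x$ with $x$ real and nonzero, so that $\eta^w=\eta^{-1}\ne\eta$. For $\pi\in\operatorname{Irr}G$, let $a_\eta(\pi)$ be the largest $a\ge0$ such that $R_a\pi$ has a factor with first component $\eta^{\times a}$. The next lemma is as in [GT, §5] and [GS, §3].

**Lemma 7.2.** *Put $a=a_\eta(\pi)$. The summand of $R_a\pi$ with cuspidal support $(\eta,\dots,\eta)$ is an irreducible representation $\eta^{\times a}\otimes\pi_\eta$. The representation $\pi$ is the unique irreducible subrepresentation of $\eta^{\times a}\rtimes\pi_\eta$. Moreover,*
$$a_\eta(\pi^\vee)=a,\qquad(\pi^\vee)_\eta\cong(\pi_\eta)^\vee.$$

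*Proof.* By (F4) and (F5), $R_a\pi$ has an irreducible quotient $\eta^{\times a}\otimes\sigma$. We check that it is isolated, using (F2).

A term with $a_3>0$ has $\eta^{-1}$ in the support of its first component. In a term with $a_2>0$, the support of $\tau_4$ is not $(\eta,\dots,\eta)$, by maximality of $a$. So Lemma 7.1 applies. The last two assertions follow from $R_a(\pi^\vee)\cong(R_a\pi)^{w\vee}$. ∎

The third lemma uses the argument underlying the Langlands classification.

**Lemma 7.3.** *Suppose $\pi\in\operatorname{Irr}G$ has no embedding into $\tau\rtimes\sigma$ with $\tau\in\operatorname{Irr}\mathrm{GL}_a$ cuspidal, $a\geq1$ and $\tau\notin\mathcal C_\chi$. Then $\pi^\vee\cong\bar\pi$.*

*Proof.* We first show:

(∗) For every factor $\tau\otimes\sigma$ of every $R_a\pi$, the cuspidal support of $\tau$ lies in $\mathcal C_\chi$.

If not, embed $\tau$ in a product of cuspidal representations. By (F5), the first term outside $\mathcal C_\chi$ commutes with all preceding terms, so we can move it to the front. Transitivity of Jacquet functors, (F4) and Frobenius reciprocity then give an embedding forbidden by the hypothesis.

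We now show by induction on $n$ that (∗) implies $\pi^\vee\cong\bar\pi$. If $e(\tau)\geq0$ for all factors $\tau\otimes\sigma$ of all $R_a\pi$ with $a\ge1$, then $\pi$ is unitary by (F3), and we are done.

Otherwise, let $e_0<0$ be the least of these exponents, and let $a$ be the largest index at which it occurs. By (F4), there is an irreducible quotient $\tau\otimes\sigma$ of $R_a\pi$ with $e(\tau)=e_0$.

The exponent of a representation of a general linear group is the weighted mean of the exponents of the components of any factor of a Jacquet module. So, in the notation of (F2), the minimality of $e_0$ and the maximality of $a$ give
$$e(\tau_1)\ge e_0,\qquad e(\tau_3)\le e_0,\qquad e(\tau_4)>e_0$$
whenever these components are present. In particular, $e(\tau_3^w)\ge-e_0>e_0$. Every term of (F2) other than $\tau\otimes\sigma$ therefore has exponent greater than $e_0$. Thus $\tau\otimes\sigma$ is isolated.

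By (F3), $\tau\nu^{-e_0}$ is tempered. By (∗) and (F5), it is a product of representations $\chi\mathrm{St}_k$. Hence $\tau^{w\vee}\cong\tau\cong\bar\tau$. The representation $\sigma$ inherits (∗), so $\sigma^\vee\cong\bar\sigma$ by induction.

Lemma 7.1 now embeds $\pi^\vee$ in $\bar\tau\rtimes\bar\sigma$, whose only irreducible subrepresentation is $\bar\pi$. ∎

## 8. Proof of the Theorem

For irreducible $\pi$ and $\pi'$, put
$$\mathsf m(\pi,\pi')=\dim\operatorname{Hom}_{G\times G'}(\omega,\pi\otimes\pi').$$
This is the multiplicity of $\pi'$ in $\theta(\pi)$. Write $\mathsf m_a$ for the same function attached to $\omega_{a,a}$.

**Proposition 8.1.** *If $s\le0$, then for all $\pi,\sigma\in\operatorname{Irr}G$,*
$$\sum_{\pi'\in\operatorname{Irr}G'}\mathsf m(\pi,\pi')\,\mathsf m(\sigma,\pi'^\vee)\ \le\ \begin{cases}1&\text{if }\sigma\cong\pi^\vee,\\0&\text{otherwise.}\end{cases}\tag{8.1}$$

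*Proof.* We use induction on $n$. For integers $t\ge1$, put $\eta_t=\chi\nu^{s+1/2-t}$. These characters have negative exponent.

*Case A: $a_{\eta_t}(\pi)=0$ for all $t\ge1$.* This includes $n=0$.

Choose bases of the finitely many nonzero Hom spaces in (8.1). They give surjections from $\omega$ onto
$$\bigoplus_{\pi'}(\pi\otimes\pi')^{\oplus\mathsf m(\pi,\pi')}\qquad\text{and}\qquad\bigoplus_{\pi'}(\sigma\otimes\pi'^\vee)^{\oplus\mathsf m(\sigma,\pi'^\vee)}.$$
Tensor these maps and take $G'$-coinvariants. This bounds the left side of (8.1) by $\dim\operatorname{Hom}(\mathcal R,\pi\otimes\sigma)$. By Proposition 5.2, that is at most $\dim\operatorname{Hom}(I_{-2s},\pi\otimes\sigma)$.

Suppose a quotient with $t\ge1$ in Lemma 5.3 had a nonzero map to $\pi\otimes\sigma$. By (F1), $R_t\pi$ would have a factor whose first component is the character $\chi\nu^{s-t/2}$ of $\mathrm{GL}_t$. Then $R_1\pi$ would have a factor with first component
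$$\chi\nu^{s-t/2-(t-1)/2}=\eta_t,$$
contrary to assumption.

So $\operatorname{Hom}(I_{-2s},\pi\otimes\sigma)$ embeds in $\operatorname{Hom}(\mathcal S(G),\pi\otimes\sigma)$. The dimension of the latter is the right side of (8.1).

*Case B: $a=a_\eta(\pi)>0$ for some $\eta=\eta_t$ with $t\geq1$.* Put $\eta'=\eta\chi\chi'$. The exponent $s+\frac12-t$ differs from $0$, from $s+\frac12$ and from $-s+\frac12$. So Lemma 7.2 and Corollary 4.2 apply to $\eta$, and their mirror images apply to $\eta'$.

Suppose $\mathsf m(\pi_1,\pi')\ne0$. Corollary 4.2 gives $a_{\eta'}(\pi')\ge a_\eta(\pi_1)$, and its mirror image gives the reverse inequality. Call the common value $b$. By Lemma 7.2, the summand of $R_b\pi'$ supported on $\eta'$ is $\eta'^{\times b}\otimes\pi'_{\eta'}$. Corollary 4.2 therefore gives
$$\mathsf m(\pi_1,\pi')\le\mathsf m_b\big((\pi_1)_\eta,\ \pi'_{\eta'}\big).$$

We may assume that the sum in (8.1) is nonzero. For each $\pi'$ contributing to it,
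$$a=a_{\eta'}(\pi')=a_{\eta'}(\pi'^\vee)=a_\eta(\sigma).$$
By Lemma 7.2, the map $\pi'\mapsto\pi'_{\eta'}$ is injective on these $\pi'$ and commutes with contragredients. So the sum is at most
$$\sum_{\sigma'\in\operatorname{Irr}G'_a}\mathsf m_a(\pi_\eta,\sigma')\,\mathsf m_a(\sigma_\eta,\sigma'^\vee).$$

The pair $(W_a,V_a)$ has the same value of $s$. By induction, this sum equals 1 and $\sigma_\eta\cong(\pi_\eta)^\vee$. Lemma 7.2 then gives $\sigma\cong\pi^\vee$. ∎

Say that $\pi'\in\operatorname{Irr}G'$ *occurs* in $\omega$ if $\operatorname{Hom}_{G'}(\omega,\pi')\ne0$. By Section 6, this is equivalent to $\mathsf m(\pi,\pi')\ne0$ for some $\pi$.

**Proposition 8.2.** *If $\pi'$ occurs in $\omega$, then so does $\pi'^\vee$.*

*Proof.* We use induction on $m$. Suppose first that $\pi'$ satisfies the hypothesis of Lemma 7.3 for $\chi'$. This includes $m=0$. Then $\pi'^\vee\cong\bar\pi'$, which occurs because $\bar\omega\cong\omega$.

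Otherwise $\pi'\hookrightarrow\tau\rtimes\sigma'$, where $\sigma'$ is irreducible and $\tau\notin\mathcal C_{\chi'}$ is an irreducible cuspidal representation of some $\mathrm{GL}_a$ with $a\geq1$. By the mirror image of Corollary 4.2, $a$ is at most the Witt index of $W$, and $\sigma'$ occurs in $\omega_{a,a}$. By induction, so does $\sigma'^\vee$.

Now take the Jacquet module of $\omega$ on the side of $G$. Proposition 4.1(4) gives $\mathrm{GL}_a\times G'$-equivariant surjections
$$Q^a\twoheadrightarrow\tilde\tau\otimes(\tau^\vee\rtimes\omega_{a,a})\twoheadrightarrow\tilde\tau\otimes(\tau^\vee\rtimes\sigma'^\vee)\twoheadrightarrow\tilde\tau\otimes\pi'^\vee.$$
Call the composite $f$.

There is an element $z$ of the Bernstein centre of $\mathrm{GL}_a$ that acts as 1 on $\tilde\tau$ and as 0 on $R_a\omega/Q^a$. If $a>1$, take the projector onto the cuspidal part. If $a=1$, the group $\mathrm{GL}_1$ acts on $R_1\omega/Q^1$ by $\eta_0$, and $\tilde\tau\not\cong\eta_0$, so (F4) provides $z$.

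The map $f\circ z$ is defined on all of $R_a\omega$ and agrees with $f$ on $Q^a$. It is thus a nonzero $G'$-map from a quotient of $\omega$ to a multiple of $\pi'^\vee$. So $\pi'^\vee$ occurs. ∎

**End of the proof.** Part 1 was proved in Section 6. We prove parts 2–4 for both groups at once, so we may assume $s\le0$.

Let $\pi'$ occur in $\omega$. By Proposition 8.2, there is $\sigma$ with $\mathsf m(\sigma,\pi'^\vee)\ne0$. By (8.1), every $\pi$ with $\mathsf m(\pi,\pi')\ne0$ is isomorphic to $\sigma^\vee$. So $\pi'$ determines $\pi$, and
$$\mathsf m(\pi,\pi')\ne0\ \Longrightarrow\ \mathsf m(\pi^\vee,\pi'^\vee)\ne0.$$
Using (8.1) once more, we get, for every $\pi$,
$$\sum_{\pi'}\mathsf m(\pi,\pi')\le\sum_{\pi'}\mathsf m(\pi,\pi')\,\mathsf m(\pi^\vee,\pi'^\vee)\le1 .$$

Thus $\mathsf m$ is the characteristic function of the graph of a bijection between a subset of $\operatorname{Irr}G$ and a subset of $\operatorname{Irr}G'$. This graph is stable under contragredients. Parts 2–4 follow in both directions. ∎

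**Remark.** In all four cases, every $\pi'\in\operatorname{Irr}G'$ occurs once the Witt index of $W$ is at least $m$. Take $a=m$ in the mixed model and restrict functions to the closed subset $G'\subset M_{m,m}$. This maps $\omega$ onto $\mathcal S(G')\otimes\omega_{m,0}$, which as a representation of $G'$ is a multiple of the regular representation. So in this range $\theta$ is an injection $\operatorname{Irr}G'\to\operatorname{Irr}G$.

## References

[BHLS] A. I. Badulescu, G. Henniart, B. Lemaire, V. Sécherre, *Sur le dual unitaire de GL_r(D)*, Amer. J. Math. 132 (2010), 1365–1396.

[BZ1] J. Bernstein, A. Zelevinsky, *Representations of the group GL(n,F), where F is a non-archimedean local field*, Russian Math. Surveys 31 (1976).

[BZ2] J. Bernstein, A. Zelevinsky, *Induced representations of reductive p-adic groups I*, Ann. Sci. École Norm. Sup. 10 (1977).

[Bl] L. Blasco, *Paires duales réductives en caractéristique 2*, Mém. Soc. Math. France 52 (1993).

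[FS] J. Fintzen, D. Schwein, *Construction of tame supercuspidal representations in arbitrary residue characteristic*, arXiv:2501.18553.

[GS] W. T. Gan, B. Sun, *The Howe duality conjecture: quaternionic case*, Progr. Math. 323 (2017), 175–192.

[GT] W. T. Gan, S. Takeda, *A proof of the Howe duality conjecture*, J. Amer. Math. Soc. 29 (2016), 473–493.

[HO] A. Hahn, O. T. O'Meara, *The Classical Groups and K-Theory*, Springer, 1989.

[Ho] R. Howe, *θ-series and invariant theory*, Proc. Sympos. Pure Math. 33, Part 1 (1979).

[JL] H. Jacquet, R. Langlands, *Automorphic Forms on GL(2)*, Lecture Notes in Math. 114, 1970.

[K1] S. Kudla, *On the local theta-correspondence*, Invent. Math. 83 (1986), 229–255.

[K2] S. Kudla, *Splitting metaplectic covers of dual reductive pairs*, Israel J. Math. 87 (1994).

[LM] E. Lapid, A. Mínguez, *On parabolic induction on inner forms of the general linear group over a non-archimedean local field*, Selecta Math. 22 (2016); arXiv:1411.6310.

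[Li] J.-S. Li, *Singular unitary representations of classical groups*, Invent. Math. 97 (1989).

[Mi] A. Mínguez, *Correspondance de Howe explicite: paires duales de type II*, Ann. Sci. École Norm. Sup. 41 (2008).

[MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291, 1987.

[Ra] S. Rallis, *On the Howe duality conjecture*, Compositio Math. 51 (1984).

[Re] D. Renard, *Représentations des groupes réductifs p-adiques*, Cours Spécialisés 17, Soc. Math. France, 2010.

[SZ] B. Sun, C.-B. Zhu, *Conservation relations for local theta correspondence*, J. Amer. Math. Soc. 28 (2015).

[Ta] Y. Takaya, *Characteristic-free approaches around Yu's construction*, arXiv:2605.03638.

[Tr] J. Trias, *Modular Weil representation and compatibility of cuspidals with congruences*, arXiv:2601.16132.

[Wa] J.-L. Waldspurger, *Démonstration d'une conjecture de dualité de Howe dans le cas p-adique, p ≠ 2*, Israel Math. Conf. Proc. 2 (1990).

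[We] A. Weil, *Sur certains groupes d'opérateurs unitaires*, Acta Math. 111 (1964), 143–211.
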